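\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{Theorem}{\bf Theorem}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\p{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cC{{\mathcal C}}
\def\cU{{\mathcal U}}
\def\e{\varepsilon}
\def\hc{h_{\textup{crit}}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\card}{Card}

\begin{document}

\title{Large Galois orbits of postcritically finite rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge2$, we show that outside a proper subvariety of the moduli space of rational maps of degree $d$, a postcritically finite map with $n$ postcritical points has at least $\exp(n^{\kappa_d})$ Galois conjugates. The exponent $\kappa_d$ is explicit, and tends to the optimal value $1$ as $d\to\infty$. We also obtain a quasi-polynomial Lehmer inequality for the critical height. The conjugates come from wild ramification at $2$, which we detect through the $2$-adic bifurcation measure.
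\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction.}

Postcritically finite maps play in the moduli space $\cM_d$ of rational maps of degree $d$ the role that CM points play in a Shimura variety. Two parts of this analogy are now theorems. The first is equidistribution towards the bifurcation measure, proved by Favre and Gauthier~\cite{FG} for polynomials, and by Yuan and Zhang~\cite{YZ} and Gauthier~\cite{G} for rational maps. The second is the dynamical Andr\'e--Oort conjecture, recently proved by Ji and Xie~\cite{JX}.

This paper deals with a third part, the size of Galois orbits. By theorems of Siegel and Tsimerman~\cite{T}, the degree of a CM point is at least a power of its discriminant. For a postcritically finite map the natural complexity is $d^n$, where $n$ is the number of postcritical points. Apart from flexible Latt\`es maps, Thurston's rigidity theorem~\cite{DH} and B\'ezout's theorem bound the number of conjugates by $\exp(C_d\,n)$, and the analogy suggests a lower bound of the same shape. Equidistribution alone gives no such bound: in~\cite{FG}, all maps with given combinatorics are counted together, and a single Galois orbit among them could be small.

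\medskip

We denote by $\cC(f)$ the critical set of $f\in\Rat_d$, by $\cP(f)=\bigcup_{k\ge1}f^k(\cC(f))$ its postcritical set, and by $\Q(f)$ the field of definition of the point $[f]\in\cM_d$. We set
$$
\kappa_d:=\frac1{15}\ \text{ if } d\le15,\qquad
\kappa_d:=\frac{r-2}{r+4}\ \text{ if } 2^r\le d<2^{r+1}\text{ with } r\ge4 .
$$

\begin{Theorem}\label{tm1}
For every $d\ge2$ there is a Zariski closed set $Z_d\subsetneq\cM_d$ with the following property. If $f$ is postcritically finite, $[f]\notin Z_d$ and $n=\card\cP(f)$, then
$$[\Q(f):\Q]\ \ge\ \exp(n^{\kappa_d}).$$
More precisely, $\Q(f)$ has a place above $2$ whose wild ramification index is at least $\exp(n^{\kappa_d})$.
\end{Theorem}

Since $\kappa_d\to1$, the exponent is asymptotically optimal. Using~\cite{JX}, the condition $[f]\notin Z_d$ can be replaced by a combinatorial one.

\begin{Theorem}\label{tm2}
There is an integer $m_d$ such that the conclusion of Theorem~\ref{tm1} holds for every rational map of degree $d$ whose $2d-2$ critical points land on cycles of pairwise coprime periods, all at least $m_d$.
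\end{Theorem}

The method applies to all maps whose critical height $\hc(f):=\sum_{c\in\cC(f)}\hat h_f(c)$ is small. Here $\hat h_f$ is the canonical height of $f$, and critical points are counted with multiplicity.

\begin{Theorem}\label{tm3}
There is a constant $C=C(d)$ such that the following holds for every $f\in\Rat_d(\bar\Q)$ with $[f]\notin Z_d$.
\begin{enumerate}
\item If $f$ is not postcritically finite and $D=[\Q(f):\Q]$, then
$$\hc(f)\ge\exp\big(-C(\log 2D)^{1/\kappa_d}\big).$$
\item If $f$ is postcritically finite and defined over a number field $K$ of degree $D$, then $f$ has at most $C(\log 2D)^{1/\kappa_d}$ preperiodic points in $\p^1(K)$.
\end{enumerate}
\end{Theorem}

Baker~\cite{Ba} proved that a given rational map has $O(D\log D)$ points of very small height in a field of degree $D$; see~\cite{Ya} for a uniform version. Postcritically finite maps other than flexible Latt\`es maps have bounded height~\cite{BIJL}, so his method gives $[\Q(f):\Q]\gg n/\log n$. To our knowledge, no superlinear bound was available in general degree. For fixed polynomials that reduce to a power of the Frobenius map, Lehmer-type bounds were proved by Habegger and Schmidt~\cite{HS} and by Mello~\cite{Me}. Their approach requires $d$ to be a prime power.

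\medskip

Our proof has three ingredients. The first is local. In Section~\ref{sec:local} we describe an open set of $2$-adic rational maps whose Julia set meets, for infinitely many $j$, a family of $2^j$ explicit discs. A field that meets most of these discs contains about $2^j$ independent square roots, so its degree is doubly exponential in $j$. The equilibrium measure of each disc is only exponentially small in $j$.

The second ingredient is that this open set has positive $2$-adic bifurcation measure. In Section~\ref{sec:mis} we construct in it a map whose critical points all land on $2$-adically repelling cycles. Postcritically finite maps with $p$-adically repelling cycles appear in~\cite{BIJL}, and $p$-adic Misiurewicz bifurcations in~\cite{RL}. In Section~\ref{sec:bif} we transpose the rescaling argument of Buff and Epstein~\cite{BE} to show that our map lies in the support of the measure. By~\cite{YZ}, a definite proportion of the conjugates of a generic postcritically finite map then lie in the open set.

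Finally, the product formula forces the postcritical set of one of these conjugates to be well spread over its Julia set, see Section~\ref{sec:global}. This step follows Baker~\cite{Ba}, Baker and Rumely~\cite{BR1}, and Favre and Rivera-Letelier~\cite{FRL}. The idea of exploiting the distribution of small points at a place of bad reduction goes back to Benedetto~\cite{Be}, and Looper~\cite{Lo} used it to obtain constraints on ramification.

\medskip

We do not reach the exponential bound that one expects, and the set $Z_d$ is not explicit. Some exceptional set is needed for the ramification statement, since the centers of the quadratic family $z^2+c$ are unramified at $2$. In particular, our results say nothing about polynomials.

\section{At a place above $2$.}\label{sec:local}

In this section and the next we work over $\C_2$, with $|2|=1/2$. We write $\cO$ for its ring of integers, $\bar x$ for the residue of $x\in\cO$, and $\|x,y\|$ for the chordal distance.

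Let $L\subset\C_2$ be the completion of the maximal unramified extension of $\Q_2$. For a finite extension $M$ of $L$, we set
$$\rho(M):=\dim_{\F_2}\,(L^\times\cap M^{\times2})/L^{\times2}.$$
By Kummer theory $2^{\rho(M)}$ divides $[M:L]$. The residue field of $M$ is algebraically closed and $(1+2y)^2=1+4(y+y^2)$. Hence every element of $M\cap(1+4\cO)$ is a square in $M$.

\subsection{An unramified tower.}

Consider the quadratic map $\theta(z):=z/(z-1)^2$. Its critical points are $\pm1$, and
\begin{equation}\label{eq:theta}
\theta(1/z)=\theta(z),\qquad 1+4\theta(z)=\Big(\frac{z+1}{z-1}\Big)^2 .
\end{equation}
Put $T_j:=\theta^{-j}(1)$. This set is stable under $z\mapsto1/z$. Modulo $2$, the next lemma describes Wiedemann's tower~\cite{W}.

\begin{lemma}\label{lm:tower}
The set $T_j$ consists of $2^j$ units of $L$, each of which is a square in $L$. Their residues are the conjugates of an element of degree $2^j$ over $\F_2$.
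\end{lemma}

\begin{proof}
We argue by induction, adding the claim that $\bar s$ and $1/\bar s$ have trace $1$ from $\F_2(\bar s)$ to $\F_2$ for $s\in T_j$. All of this is clear for $T_0=\{1\}$.

The preimages $s'$ of $s\in T_j$ are the roots of $x^2-(2+1/s)x+1$. The reduction $x^2+x/\bar s+1$ is separable, so they are units of $L$. It is irreducible over $\F_2(\bar s)$ because $\bar s$ has trace $1$. Its roots are inverse to each other and have sum $1/\bar s$. They therefore have degree $2^{j+1}$ and trace $1$ over $\F_2$. The residues of $T_{j+1}$ form a Frobenius-stable set with at most $2^{j+1}$ elements, hence a single orbit. Finally $s'=s\,(s'-1)^2$ is a square.
\end{proof}

For $j\ge1$ and $s\in T_j$, choose a square root $x_s$ of $1-s$. Both $x_s$ and $x_s-1$ are units. Define
$$
z_s:=\frac{x_s+1}{x_s-1},\qquad D_s:=\{|z-z_s|\le 1/8\},\qquad D'_s:=\{|z-z_s|\le1/4\}.
$$
The involution $x=(z+1)/(z-1)$ satisfies $z-1=2/(x-1)$. It maps $D_s$ onto $x_s(1+4\cO)$ and $D_s'$ onto $x_s(1+2\cO)$. In particular the discs $D'_s$, $s\in T_j$, are pairwise disjoint subsets of $\cO$.

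\begin{proposition}\label{prop:miss}
Let $M$ be a finite extension of $L$, and let $j\ge1$. Then at least $2^{j-1}-\rho(M)$ of the discs $D'_s$, $s\in T_j$, contain no point of $M$.
\end{proposition}

\begin{proof}
If $z\in M\cap D'_s$, then $x=(z+1)/(z-1)$ lies in $M$ and $x^2\in(1-s)(1+4\cO)$. Hence $1-s$ is a square in $M$. It is thus enough to show that the classes of the $1-s$, $s\in T_j$, span a subspace of dimension at least $2^{j-1}$ in $L^\times/L^{\times2}$.

Write $s=t^2$ with $t\in L$. Then
$$1-s=(1-t)^2(1+2b_s),\qquad b_s:=\frac t{1-t}.$$
The map $\bar b\mapsto(1+2b)L^{\times2}$ is a homomorphism from $(\bar\F_2,+)$ to $L^\times/L^{\times2}$. It is injective, since a square of $L$ that is congruent to $1$ modulo $2$ is congruent to $1$ modulo $4$.

By Lemma~\ref{lm:tower}, the $\bar b_s$ are the conjugates of an element of degree $2^j$. Let $\sigma$ be the Frobenius map. As $\sigma^{2^j}-1=(\sigma-1)^{2^j}$, the span of the $\bar b_s$ is a cyclic module $\F_2[\sigma]/(\sigma-1)^e$, of dimension $e$. It is not killed by $\sigma^{2^{j-1}}-1=(\sigma-1)^{2^{j-1}}$, so $e>2^{j-1}$.
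\end{proof}

\subsection{The model maps.}

From now on $d\ge2$ is fixed, and $\kappa:=\kappa_d$. We set
$$
(r,\ell,\tau):=(1,1,2)\ \text{ if } d\le15,\qquad
r:=\lfloor\log_2d\rfloor,\ \ \ell:=r-2,\ \ \tau:=1/\ell\ \text{ if } d\ge16 .
$$
In both cases the positive number $\beta:=2\tau\log_2d-1$ satisfies
\begin{equation}\label{eq:beta}
\kappa<1/\beta .
\end{equation}
For $w\in\C_2^\times$ we denote by $[w]$ the closed disc $w(1+8\cO)$.

\begin{definition}
A \emph{model} is a map $g=\phi_r\circ\cdots\circ\phi_1$ with $\phi_i=a_i\theta$, where
\begin{itemize}
\item if $r=1$, then $a_1\in[-1/4]$;
\item if $r\ge4$, then $a_2,a_r\in[-1/4]$, and $a_i\in[1]$ for all other $i$.
\end{itemize}
Let $W:=\{1/16\le|z|\le16\}$. A rational map $f$ over $\C_2$, of any degree, is \emph{admissible} if $\sup_{z\in W}\|f(z),g(z)\|\le2^{-14}$ for some model $g$.
\end{definition}

A model has degree $2^r\le d$. Admissibility is an open condition, by the ultrametric inequality. We put $B:=[-1/4]$.

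\begin{lemma}\label{lm:chain}
Let $f$ be admissible, let $j$ be a positive multiple of $\ell$, and let $s\in T_j$. Then $f^k(D_s)=B$ for some $k\le\tau j+2$.
\end{lemma}

\begin{proof}
The map $\theta$ is an isometry on every residue class other than those of $1$ and $\infty$, and $\theta(z)/z\in1+8\cO$ when $|z|\le1/4$. Together with~\eqref{eq:theta}, this gives
$$
\theta([w])=[w]\ \text{ if }|w|\le1/4,\qquad \theta([w])=[1/w]\ \text{ if }|w|\ge4,
$$
and $\theta([s])=[\theta(s)]$ for $s\in T_j$, $j\ge1$. Squaring maps $1+4\cO$ onto $1+8\cO$, so~\eqref{eq:theta} also gives $\theta(D_s)=[-s/4]$.

Suppose first that $f=g$ is a model. If $r\ge4$, the maps $\phi_1$ and $\phi_2$ act by
$$D_s\to[-s/4]\to[1/s]\qquad\text{and}\qquad[-s/4]\to[-4/s]\to[1/s].$$
The remaining $r-2$ factors send $[1/s]$ onto $[-\theta^{\ell}(s)/4]$. Hence $g^{j/\ell}(D_s)=B$. If $r=1$, then $g$ acts by
$$D_s\to[s/16]\to[-4/s]\to[1/s]\to[-\theta(s)/4]\qquad\text{and}\qquad[-s/4]\to[1/s],$$
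so that $g^{2j+2}(D_s)=B$.

All the discs in these chains lie in $W$ and have radius at least $2^{-5}$. If $f$ is admissible, then $|f-g|\le2^{-6}$ on each disc of the chain before the last. So $f$ maps this disc onto the same disc as $g$ does.
\end{proof}

\subsection{Energy of a finite set.}\label{sec:energy}

The following definitions make sense at any place. Let $F$ be a homogeneous lift of $f\in\Rat_d$, and let $\|\cdot\|$ be the maximum norm. Set $H_f:=\lim_kd^{-k}\log\|F^k\|$. Then $u_f:=H_f-\log\|\cdot\|$ is a function on $\p^1$. The Arakelov--Green function of $f$ is
$$G_f(x,y):=-\log|x\wedge y|+H_f(x)+H_f(y)-\frac{\log|\Res F|}{d(d-1)},$$
where $x,y$ also denote arbitrary lifts. For a set $X\subset\p^1$ of $n\ge2$ points we put
$$E_f(X):=\frac1{n^2}\sum_{x\ne y\in X}G_f(x,y).$$

Over $\C_2$ we use the following facts, for which we refer to~\cite[\S4]{FRL} and~\cite[Chapters 8 and 10]{BR2}. The functions $u_f$ and $G_f$ extend to the Berkovich line. The function $u_f$ depends continuously on $F$ for the uniform norm. It is H\"older continuous, locally uniformly in $F$. The equilibrium measure $\mu_f$ satisfies $f^*\mu_f=d\mu_f$ and $\int G_f(x,y)\,d\mu_f(x)=0$, and its support contains the repelling periodic points. The pairing $(\nu,\nu'):=\iint G_f\,d\nu\,d\nu'$ is positive semi-definite on signed measures supported on finitely many non-classical points. The measure of a disc means that of the associated Berkovich disc.

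\begin{theorem}\label{tm:local}
Let $f_0\in\Rat_d(\C_2)$ be admissible, with a repelling periodic point in $B$. Then $f_0$ has a neighborhood $\cU$ with the following property. For every $A>0$ there are $c>0$ and $n_0$ such that, if $f\in\cU$, $M$ is a finite extension of $L$, and $X\subset\p^1(M)$ is a set of $n\ge n_0$ points with $E_f(X)\le A\log n/n$, then
$$\rho(M)\ge c\,(n/\log n)^{1/\beta}.$$
\end{theorem}

The proof uses a lower bound for the energy of a set that avoids some discs.

\begin{lemma}\label{lm:energy}
There is a constant $C$ such that the following holds for all $f$ near $f_0$. Let $j\ge1$ and $S\subset T_j$. Suppose that $\mu_f(D_s)\ge m$ and $X\cap D'_s=\emptyset$ for all $s\in S$. Then
$$E_f(X)\ge\card(S)\,m^2\log2-C\,\frac{\log n}{n}.$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{tm:local}]
Let $p\in B$ be a repelling periodic point of $f_0$. The function $\psi=\log^+\big(4^{-1}/\max\{|z-p|,8^{-1}\}\big)$ is supported in $B$, and $\int\psi\,d\mu_{f_0}>0$. Up to a constant, $\int\psi\,d\mu_f$ is a difference of two values of $u_f$, so it is continuous in $f$. We may thus choose $\cU$ so that every $f\in\cU$ is admissible, satisfies Lemma~\ref{lm:energy}, and has $\mu_f(B)\ge c_1$ for a fixed $c_1>0$.

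We have $\mu_f(f(D))\le d\,\mu_f(D)$ for any disc $D$. By Lemma~\ref{lm:chain}, it follows that $\mu_f(D_s)\ge c_1d^{-\tau j-2}$ whenever $s\in T_j$ and $\ell$ divides $j$.

Let $j$ be the least positive multiple of $\ell$ with $2^{j-2}\ge\rho(M)$. By Proposition~\ref{prop:miss}, the set $X$ avoids at least $2^{j-2}$ of the discs $D'_s$. Lemma~\ref{lm:energy} gives
$$2^{-\beta j}=2^jd^{-2\tau j}\le C'\,\frac{\log n}{n}.$$
For large $n$ this forces $j>\ell$. The minimality of $j$ then gives $\rho(M)>2^{j-\ell-2}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:energy}]
For $x\in X$, let $\zeta_x$ be the Berkovich point attached to the chordal disc of center $x$ and radius $n^{-a}$. We fix $a\ge3$ so large that $|u_f(\zeta_x)-u_f(x)|=O(1/n)$. Then $G_f(\zeta_x,\zeta_y)\le G_f(x,y)+O(1/n)$ for $x\ne y$, and $G_f(\zeta_x,\zeta_x)=O(\log n)$. So $\nu:=\frac1n\sum_x\delta_{\zeta_x}$ satisfies
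$$(\nu,\nu)\le E_f(X)+C\,\frac{\log n}{n}.$$

Let $\xi_s$ and $\xi'_s$ be the points attached to $D_s$ and $D'_s$, and put $\nu':=\sum_{s\in S}(\delta_{\xi_s}-\delta_{\xi'_s})$. Consider
$$\varphi(z):=\sum_{s\in S}\log\frac{\max\{|z-z_s|,1/4\}}{\max\{|z-z_s|,1/8\}}.$$
This function is non-negative, equals $\log2$ on $D_s$ for $s\in S$, and vanishes at each $\zeta_x$. The potential $\int G_f(\cdot,y)\,d\nu'(y)$ differs from $\varphi$ by a constant and has $\mu_f$-mean zero. It is thus equal to $\varphi-\int\varphi\,d\mu_f$. Hence
$$(\nu',\nu')=\card(S)\log2,\qquad -(\nu,\nu')=\int\varphi\,d\mu_f\ge\card(S)\,m\log2 .$$
The Cauchy--Schwarz inequality gives $(\nu,\nu)\ge\card(S)\,m^2\log2$.
\end{proof}

\section{Misiurewicz maps over $\C_2$.}\label{sec:mis}

\begin{definition}
A map $f\in\Rat_e(\C_2)$ is \emph{Misiurewicz} if it has $2e-2$ distinct critical points, $\cP(f)$ is finite and disjoint from $\cC(f)$, and every cycle in $\cP(f)$ is repelling for the $2$-adic absolute value.
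\end{definition}

This section is devoted to the following existence result.

\begin{theorem}\label{tm:exist}
For every $e\ge2^r$ there is an admissible Misiurewicz map of degree $e$ that has a repelling periodic point in $B$, and another one outside $W$.
\end{theorem}

\subsection{Basics.}

Suppose that $f$ has a repelling periodic point. Then its Julia set in $\p^1(\C_2)$ has no isolated point, and the backward orbit of any Julia point is dense in it~\cite{H}. Repelling periodic points are also dense in it~\cite{Bez}. At a repelling point of period $p$ and multiplier $m$ there is a local parameterization $\Psi$ with $f^p\circ\Psi(x)=\Psi(mx)$, which depends analytically on $f$.

We use the transversality theorem of Buff and Epstein~\cite{BE}. Let $f$ be postcritically finite with simple critical points and $\cC(f)\cap\cP(f)=\emptyset$, and assume that $f$ is not a flexible Latt\`es map. For $h$ near $f$, let $c_i(h)$ be the critical points of $h$, and let $v_i(h)$ be the continuation of $f(c_i)$ as a preperiodic point. Then
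\begin{equation}\label{eq:BE}
h\longmapsto\big(h(c_i(h))-v_i(h)\big)_{1\le i\le2e-2}
\end{equation}
is a submersion at $f$, and the kernel of its differential is tangent to the conjugacy class of $f$. This statement is algebraic, so it holds over $\C_2\simeq\C$. It applies to Misiurewicz maps, because flexible Latt\`es maps have integer multipliers.

We also use the implicit function theorem in the following form.

\smallskip
\noindent(IFT) \emph{Let analytic maps $\Phi_k$ converge to $\Phi$ uniformly on a polydisc around $x_0$. If $\Phi(x_0)=0$ and $\Phi$ is a submersion at $x_0$, then for large $k$ the map $\Phi_k$ has a zero $x_k$, with $x_k\to x_0$.}

\subsection{A Misiurewicz model.}

\begin{proof}[Proof of Theorem~\ref{tm:exist} for $e=2^r$]
Write $a_i=\alpha_i$ or $a_i=-\alpha_i/4$, so that the models $g_\alpha$ are parameterized by $\alpha\in(1+8\cO)^r$. We extend the sequence $\phi_i$ periodically, and follow orbits one factor at a time. The critical point $1$ of any factor has orbit $1\mapsto\infty\mapsto0\mapsto0$. The point $0$ is a repelling fixed point of $g_\alpha$, with multiplier $m(\alpha)=a_1\cdots a_r$, and it lies outside $W$.

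The disc $B$ is mapped onto $[1]$ by $\phi_2\circ\phi_1$ if $r\ge4$, and by $\phi_1$ if $r=1$. It therefore contains an iterated preimage of $0$, and hence a repelling periodic point. So we only need to find one Misiurewicz model.

\smallskip
\emph{Step 1: sending $-1$ to $1$.} Starting from $-1$, apply $\phi_i,\phi_{i+1},\ldots$ until the orbit is a unit again, and call this unit $Y_i(\alpha)$. We have $\theta(-1)=-1/4$. At every later step, $\theta(w)$ equals $w(1-w)^{-2}$ with $|w|\le1/4$, or $w^{-1}(1-1/w)^{-2}$ with $|w|\ge4$. It follows that $Y_i$ lies in the $2$-adic completion of $\Z_2[\alpha_1^{\pm1},\ldots,\alpha_r^{\pm1}]$, and is a monomial modulo $8$. For $r=1$ the orbit passes through $[1/16]$ and $[-4]$, and $Y_1\equiv\alpha_1$. For $r\ge4$ we find
\begin{align*}
Y_1&\equiv\alpha_1^{-1}\alpha_2, &
Y_2&\equiv\alpha_1\,\alpha_3\cdots\alpha_r,\\
Y_i&\equiv\alpha_i^{-1}\alpha_{i+1}\cdots\alpha_r\quad(3\le i\le r-1), &
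Y_r&\equiv\alpha_1\cdots\alpha_{r-1}.
\end{align*}

The matrix of exponents is invertible modulo $2$. Indeed, let $r\ge4$ and let $x\in\F_2^r$ be in its kernel. Row $3$ gives $x_3+\cdots+x_r=0$. Rows $2$, $1$ and $r$ then give $x_1=0$, $x_2=0$ and $x_r=0$. Rows $r-1,\ldots,3$ give $x_{r-1}=\cdots=x_3=0$.

By Hensel's lemma there is $\alpha^0\in(1+8\Z_2)^r$ with $Y_i(\alpha^0)=1$ for all $i$, and $(Y_1,\ldots,Y_r)$ is a local isomorphism at $\alpha^0$. For this parameter the orbits of $\pm1$, started at any factor, end at $0$.

\smallskip
\emph{Step 2: removing the critical relations.} Let $q\ne0$ be a repelling periodic point of $g_{\alpha^0}$, and let $\Psi_\alpha$ linearize $g_\alpha$ at $0$. Choose a very small $w^0\ne0$ such that $\Psi_{\alpha^0}((w^0)^2)$ is an iterated preimage of $q$. The orbit of this point does not end at $0$, so it avoids $\pm1$ at every step. For $\alpha$ near $\alpha^0$, the point therefore continues as a preperiodic point $\Psi_\alpha(w(\alpha)^2)$, with $w$ analytic. Its orbit still avoids $\pm1$ and lands on a repelling cycle.

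For each $i$, compose the factors that follow $Y_i$ up to the end of a period, taking at least two factors. This composition has a zero of order exactly two at $1$. Near $1$ we can write it as $\Psi_\alpha(\chi_{i,\alpha}(z)^2)$, where $\chi_{i,\alpha}$ is a local coordinate centered at $1$ that depends analytically on $\alpha$. Consider the system
$$\chi_{i,\alpha}(Y_i(\alpha))=m(\alpha)^{-k}\,w(\alpha),\qquad1\le i\le r .$$
The left hand side vanishes at $\alpha^0$ and is a local isomorphism there. The right hand side tends to $0$ uniformly as $k\to\infty$. By (IFT), for large $k$ there is a solution $\alpha$ close to $\alpha^0$.

For this parameter, $Y_i$ is close to $1$ and different from it. Its orbit passes near $\infty$, stays near $0$ until it reaches $\Psi_\alpha(w(\alpha)^2)$, and then lands on a repelling cycle. Thus no orbit of $\pm1$ meets $\pm1$ again. It follows that the critical points of $g_\alpha$ are simple, are not postcritical, and land on repelling cycles.
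\end{proof}

\subsection{Raising the degree.}

\begin{proof}[End of the proof of Theorem~\ref{tm:exist}]
Let $f$ be a map of degree $e$ as in the theorem. We obtain one of degree $e+1$ by adding a pole with a small residue outside $W$.

Choose a repelling periodic point $q\notin\cP(f)$. The grand orbit of $q$ is disjoint from $\cC(f)\cup\cP(f)$. Choose an iterated preimage $q_0\ne q$ of $q$ in a linearization disc at $q$, and let $q_k\to q$ be its successive preimages in this disc. The forward orbits of the $q_k$ accumulate only on the cycle of $q$. The complement of $W$ is open and meets the Julia set. So we can find an iterated preimage $b_0\notin W$ of $q$ that lies on none of these orbits. In particular $b_0$ is not periodic.

Put $y:=f(b_0)$, and fix $l$ with $f^l(y)=q$. For large $k$ there are points $y_k\ne y$ with $f^l(y_k)=q_k$ and $y_k\to y$. Let $\Sigma$ be the union of $\cP(f)$ and of the forward orbits of $y$ and of the $y_k$, for $k$ large. It is a countable compact set, disjoint from $\cC(f)\cup\{b_0\}$. Take an affine coordinate $w$ whose point at infinity is not in $\Sigma\cup\cC(f)\cup\{b_0\}$. For $(h,b,\eta)\in\Rat_e\times\C_2^2$ near $(f,b_0,0)$, set
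$$\tilde f(w):=h(w)+\frac{\eta^2}{w-b}.$$
Outside any neighborhood of $b_0$, the map $\tilde f$ depends analytically on the parameters and is uniformly close to $f$. Hence it is admissible, and has repelling periodic points in $B$ and outside $W$.

The critical points of $f$ have continuations $c_i(\tilde f)$. The preperiodic points $f(c_i)$, $y$ and $y_k$ have continuations $v_i(\tilde f)$, $y(\tilde f)$ and $y_k(\tilde f)$. By linearization at $q$, these are all analytic on a fixed polydisc of parameters, $y_k(\tilde f)\ne y(\tilde f)$, and $y_k(\tilde f)\to y(\tilde f)$ uniformly. Their orbits stay close to $\Sigma$ and land on repelling cycles.

Since $f'(b_0)\ne0$, we can choose an analytic square root of $h'(w)$ near $(f,b_0)$. For $\eta\neq0$ the map $\tilde f$ has two more critical points $c_\pm$, which are the solutions of $(w-b)\sqrt{h'(w)}=\pm\eta$. Their images
$$V_\pm=h(c_\pm)\pm\eta\sqrt{h'(c_\pm)}=h(b)\pm2\eta\sqrt{h'(b)}+O(\eta^2)$$
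extend analytically to $\eta=0$. Consider the system
$$\tilde f(c_i(\tilde f))=v_i(\tilde f)\quad(1\le i\le2e-2),\qquad V_+=y(\tilde f),\qquad V_-=y_k(\tilde f).$$
As $k\to\infty$, it converges to the system in which $y_k$ is replaced by $y$. The limit system is satisfied at $(f,b_0,0)$, and its differential there is onto. Indeed, the first $2e-2$ equations have zero derivative in $(b,\eta)$, and are submersive in $h$ by~\eqref{eq:BE}. The last two have Jacobian determinant $-4f'(b_0)\sqrt{f'(b_0)}\ne0$ in $(b,\eta)$.

By (IFT), for large $k$ there is a solution close to $(f,b_0,0)$. It has $\eta\ne0$, because $V_+\ne V_-$. So $\tilde f$ has degree $e+1$, and has $2e$ distinct critical points, all close to $\cC(f)\cup\{b_0\}$. Their forward orbits stay close to $\Sigma$ and land on repelling cycles. Thus $\tilde f$ is Misiurewicz.
\end{proof}

\section{The $2$-adic bifurcation measure.}\label{sec:bif}

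\subsection{A family with marked critical points.}

Put $N:=2d-2$, and fix an embedding $\bar\Q\subset\C_2$. Consider the variety of tuples $(f,c_1,\ldots,c_N)$, where $f\in\Rat_d$ has distinct critical points $c_i$ and $(c_1,c_2,f(c_1))=(0,\infty,1)$. It is a slice for the free action of $\PGL_2$ on the marked maps for which these three points are distinct. It is therefore smooth of dimension $N$, and its projection $\pi$ to $\cM_d$ has finite fibers.

The map of degree $d$ given by Theorem~\ref{tm:exist} defines a point $\lambda_0$ of this variety. By~\eqref{eq:BE} it is an isolated solution of equations over $\Q$, so it is algebraic. Let $\Lambda$ be the geometrically irreducible component that contains $\lambda_0$. Then $\pi:\Lambda\to\cM_d$ is dominant.

The hypotheses of Theorem~\ref{tm:local} are open, and $\PGL_2(\bar\Q)$ is dense in $\PGL_2(\C_2)$. After conjugating the tautological family by a fixed element of $\PGL_2(\bar\Q)$, we thus get a family $(f_\lambda)_{\lambda\in\Lambda}$ such that $f_{\lambda_0}$ is Misiurewicz and satisfies these hypotheses. Let $\cU$ be the neighborhood of $f_{\lambda_0}$ given by Theorem~\ref{tm:local}.

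Let $K_0\subset\bar\Q$ be a number field over which $\Lambda$, the family and $\lambda_0$ are defined. We write $\Lambda^{\textup{an}}$ for the Berkovich space of $\Lambda$ over the closure of $K_0$ in $\C_2$. We fix an open polydisc $U\subset\Lambda^{\textup{an}}$ around $\lambda_0$ such that $f_\lambda\in\cU$ for all $\lambda\in U(\C_2)$.

\subsection{The theorems of Yuan and Zhang.}

Consider the product of $N$ copies of the family, acting on $\Lambda\times(\p^1)^N$, and the graph of $(c_1,\ldots,c_N)$. The canonical height on this graph is $\hc(f_\lambda)$. The graph is non-degenerate in the sense of~\cite{YZ}, because the complex bifurcation measure is non-zero and charges no proper subvariety~\cite{BB}. The height inequality and the equidistribution theorem of~\cite[Chapters 5 and 6]{YZ} therefore give the following; see also~\cite{I} for the first part.

\begin{theorem}[\cite{YZ}]\label{tm:YZ}
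\mbox{}
\begin{enumerate}
\item Outside a proper Zariski closed subset of $\Lambda$, the Weil height $h(f_\lambda)$ of the coefficients of $f_\lambda$ is at most $C(1+\hc(f_\lambda))$.
\item If $\lambda_k\in\Lambda(\bar\Q)$ is a generic sequence with $\hc(f_{\lambda_k})\to0$, then the Galois orbits of the $\lambda_k$ over $K_0$ equidistribute in $\Lambda^{\textup{an}}$ towards a probability measure $\mu_{\textup{bif}}$.
\end{enumerate}
\end{theorem}

Up to a positive constant, $\mu_{\textup{bif}}$ is given locally by $\big(dd^c\sum_iH_{f_\lambda}(c_i(\lambda))\big)^N$, where $c_i$ is lifted analytically to $\mathbb A^2\setminus\{0\}$. The Monge--Amp\`ere operator is that of Chambert-Loir and Ducros~\cite[\S5.6]{CD}. It is local, invariant under analytic isomorphisms, and unchanged when the logarithm of the modulus of an invertible function is added to the potential. It is also continuous under uniform convergence of potentials that, like ours, are locally uniform limits of smooth plurisubharmonic functions.

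\subsection{Misiurewicz parameters lie in the support.}

\begin{proposition}\label{prop:prop}
There are $\e,\delta>0$ and a Zariski closed set $Y\subsetneq\Lambda$ with the following property. If $\lambda\in\Lambda(\bar\Q)\setminus Y$ and $\hc(f_\lambda)\le\e$, then $h(f_\lambda)\le1/\delta$, and a proportion at least $\delta$ of the conjugates of $\lambda$ over $K_0$ lie in $U$.
\end{proposition}

This rests on the next lemma, whose complex analogue is proved in~\cite{BE}.

\begin{lemma}\label{lm:support}
We have $\mu_{\textup{bif}}(U)>0$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:prop}]
The bound on the height follows from Theorem~\ref{tm:YZ}~(1). Suppose that the second assertion fails with $\delta=\mu_{\textup{bif}}(U)/2$, for all $\e$ and $Y$. There are only countably many subvarieties of $\Lambda$ over $K_0$. So there is a generic sequence $\lambda_k$ with $\hc(f_{\lambda_k})\to0$, each term of which has a proportion less than $\delta$ of its conjugates in $U$. As $U$ is open, this contradicts Theorem~\ref{tm:YZ}~(2).
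\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:support}]
Choose $l$ and $p$ such that each point $f^l_{\lambda_0}(c_i)$ is fixed by $f^p_{\lambda_0}$. Let $\Psi_{i,\lambda}$ linearize $f_\lambda^p$ at the continuation of this point, and let $m_i(\lambda)$ be the multiplier. By~\eqref{eq:BE}, the functions
$$t_i(\lambda):=\Psi_{i,\lambda}^{-1}\big(f^l_\lambda(c_i(\lambda))\big)$$
form a system of coordinates centered at $\lambda_0$. Let $\Omega$ be a small open polydisc around $0\in\mathbb A^N$. For large $k$, define an open embedding $\iota_k:\Omega\to U$ by $t_i(\iota_k(x))=m_i(\lambda_0)^{-k}x_i$. With $\lambda=\iota_k(x)$, we have
$$f_\lambda^{l+kp}(c_i(\lambda))=\Psi_{i,\lambda}\Big(\big(m_i(\lambda)/m_i(\lambda_0)\big)^k\,x_i\Big).$$
Now $\iota_k\to\lambda_0$ uniformly, and $|y^k-1|\le|y-1|$ when $|y|\le1$. So the right hand side converges uniformly to $\Psi_{i,\lambda_0}(x_i)$.

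We have $H_f\circ F=dH_f$. Hence, up to the logarithm of the modulus of an invertible function, the pull-back by $\iota_k$ of $d^{l+kp}\sum_iH_{f_\lambda}(c_i(\lambda))$ converges uniformly on $\Omega$ to $\sum_iH_{f_{\lambda_0}}(\Psi_{i,\lambda_0}(x_i))$. It follows that $d^{N(l+kp)}\iota_k^*\mu_{\textup{bif}}$ converges weakly to a positive multiple of $\Psi^*\mu$. Here $\Psi=(\Psi_{i,\lambda_0})_i$, and $\mu$ is the canonical probability measure of $\Phi=(f_{\lambda_0},\ldots,f_{\lambda_0})$ on $(\p^1)^N$.

It remains to check that $\mu(\Psi(\Omega))>0$. The set $\Psi(\Omega)$ is a product of discs around repelling fixed points of $f^p_{\lambda_0}$. This map has no periodic critical point, hence no exceptional point. The images of each disc under its iterates therefore form an increasing open cover of the Berkovich line~\cite[\S10.5]{BR2}. By compactness, some iterate $\Phi^{k}$ maps $\Psi(\Omega)$ onto the whole analytic space of $(\p^1)^N$. As $\Phi^*\mu=d^N\mu$, we get $\mu(\Psi(\Omega))\ge d^{-Nk}$.
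\end{proof}

\section{Galois orbits of postcritically finite maps.}\label{sec:global}

The theorems of the introduction follow from the next statement.

\begin{theorem}\label{tm:small}
There are a Zariski closed set $Z\subsetneq\cM_d$ and constants $\e>0$ and $n_0$ with the following property. Let $f\in\Rat_d$ be defined over a number field $K$, with $[f]\notin Z$ and $\hc(f)\le\e$. Suppose that $\p^1(K)$ contains $n\ge n_0$ points with $\hat h_f\le1/n$. Then $K$ has a place above $2$ whose wild ramification index is at least $4^{n^\kappa}$.
\end{theorem}

\subsection{Lower bounds for local energies.}

For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual absolute value on $\Q$, and put $w_v:=[K_v:\Q_v]/[K:\Q]$. We write $G_v$, $H_v$, $u_v$ and $E_v$ for the objects of \S\ref{sec:energy} at $v$. For distinct $x,y\in\p^1(K)$, the product formula gives
\begin{equation}\label{eq:product}
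\sum_vw_v\,G_v(x,y)=\hat h_f(x)+\hat h_f(y).
\end{equation}
The next lemma is Baker's inequality~\cite{Ba}. We recall its proof, which uses the determinant of~\cite{BR1}, because we need the dependence on $f$.

\begin{lemma}\label{lm:baker}
Let $f\in\Rat_d(K)$. There are constants $C_v\ge0$ with $\sum_vw_vC_v\le C(d)(1+h(f))$ such that
$$E_v(X)\ge-C_v\,\frac{\log n}{n}$$
for every place $v$ and every set $X\subset\p^1(K)$ of $n=d^k$ points, $k\ge1$.
\end{lemma}

\begin{proof}
Take a lift $F=(P,Q)$ with one coefficient equal to $1$, and put $R:=\Res F$. Let $\epsilon_v$ be $1$ if $v$ is archimedean, and $0$ otherwise. The standard upper and lower bounds for $\|F(x)\|_v/\|x\|_v^d$ give
$$\sup|u_v|\le C(d)\,b_v,\qquad b_v:=\epsilon_v+\log\|F\|_v+\big|\log|R|_v\big| ,$$
and $\sum_vw_vb_v\le C(d)(1+h(f))$.

Consider the $n$ forms $\prod_{j<k}M_j\circ F^j$, where each $M_j$ is a monomial of degree $d-1$. They are a basis of the binary forms of degree $n-1$, over any field in which $R\ne0$. This follows by induction on $k$: a relation $\sum_{i<m}A_iP^iQ^{m-1-i}=0$ with $\deg A_i=d-1$ forces $P$ to divide $A_0$, so $A_0=0$, and so on. The resultant is irreducible, so the determinant of this basis in the monomial basis is $\pm R^\gamma$. Comparing degrees in the coefficients of $F$ gives $2d\gamma=n\big(\frac{n-1}{d-1}-k\big)$.

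Evaluate the basis at lifts $x_1,\ldots,x_n$ of the points of $X$. The determinant of the resulting matrix is $\Delta=\pm R^\gamma\prod_{a<b}x_a\wedge x_b$. Since $\log\|F^j(x)\|_v\le d^jH_v(x)+\sup|u_v|$, we have
$$\log|\Delta|_v\le(n-1)\sum_aH_v(x_a)+(d-1)nk\sup|u_v|+\epsilon_v\,n\log n .$$
Therefore
$$\sum_{a<b}G_v(x_a,x_b)\ge-(d-1)nk\sup|u_v|-\epsilon_v\,n\log n-\frac{nk}{2d}\log|R|_v ,$$
and we can take for $C_v$ a multiple of $b_v$.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:small}.}

Let $\e$, $\delta$ and $Y$ be given by Proposition~\ref{prop:prop}. Let $Z$ be the Zariski closure of $(\cM_d\setminus\pi(\Lambda))\cup\pi(Y)$. All constants below depend only on $d$.

Let $f$ and $K\subset\bar\Q$ be as in the statement. Let $K'$ be the field generated by $K$, $K_0$ and the critical points of $f$, so that $[K':K]\le N!\,[K_0:\Q]$. The map $f$ is conjugate to $f_\lambda$ for some $\lambda\notin Y$. The conjugacy is determined by two critical points and one critical value, so both it and $\lambda$ are defined over $K'$. We thus obtain a set $X\subset\p^1(K')$ of $n'=d^k$ points, with $n/d<n'\le n$, on which $\hat h_{f_\lambda}\le1/n$.

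Apply~\eqref{eq:product} and Lemma~\ref{lm:baker} to $f_\lambda$ over $K'$. As $h(f_\lambda)\le1/\delta$, we get
$$\sum_vw_v\Big(E_v(X)+C_v\,\frac{\log n'}{n'}\Big)\le C\,\frac{\log n'}{n'},$$
and every term of the sum is non-negative. The part of the sum over the places above $2$ is an average over all embeddings $\sigma:K'\to\C_2$. A proportion at least $\delta/[K_0:\Q]$ of these embeddings fix $K_0$ and send $\lambda$ into $U$. One of them therefore satisfies
$$f_{\sigma(\lambda)}\in\cU\qquad\text{and}\qquad E_{f_{\sigma(\lambda)}}(\sigma(X))\le A\,\frac{\log n'}{n'},\qquad A:=\frac{C\,[K_0:\Q]}{\delta}.$$

Theorem~\ref{tm:local} applies to $M:=L\cdot\sigma(K')$, and gives $\rho(M)\ge c\,(n/\log n)^{1/\beta}$. The degree $[M:L]$ is the ramification index of the place of $K'$ defined by $\sigma$, and it is divisible by $2^{\rho(M)}$. The place of $K$ below it thus has wild ramification index at least $2^{\rho(M)}/[K':K]$. By~\eqref{eq:beta}, this exceeds $4^{n^\kappa}$ for large $n$. \qed

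\subsection{Proof of Theorems~\ref{tm1} and~\ref{tm3}.}

Let $[f]\in\cM_d(\bar\Q)\setminus Z$. We may assume that $f=f_\lambda$ with $\lambda\in\Lambda(\bar\Q)$. Then $f$ and all its critical points are defined over $K:=K_0(\lambda)$. This field is an extension of $\Q(f)$ of degree at most a constant $C_0$.

Suppose that $f$ is postcritically finite, and put $n=\card\cP(f)$. The points of $\cP(f)$ lie in $\p^1(K)$ and have canonical height $0$. If $n\ge n_0$, Theorem~\ref{tm:small} shows that $\Q(f)$ has a place above $2$ with wild ramification index at least $4^{n^\kappa}/C_0$. This is at least $\exp(n^\kappa)$ as soon as $n$ exceeds some $n_1\ge n_0$. By Thurston's theorem~\cite{DH}, the postcritically finite maps with $n\le n_1$ are the flexible Latt\`es maps and finitely many other classes. We define $Z_d$ by adding all of them to $Z$. Every postcritically finite class outside $Z_d$ is algebraic, by the same theorem. This proves Theorem~\ref{tm1}.

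Suppose now that some critical point $c$ has an infinite orbit, and put $D=[\Q(f):\Q]$. Let $n\ge n_0$ be the least integer with $4^{n^\kappa}>C_0D$, so that $n\le C(\log2D)^{1/\kappa}$. If $\hc(f)\le\min\{\e,d^{-n}/n\}$, then the $n$ distinct points $c,f(c),\ldots,f^{n-1}(c)$ of $\p^1(K)$ have canonical height at most $1/n$. Since $[K:\Q]\le C_0D$, this contradicts Theorem~\ref{tm:small}. This proves Theorem~\ref{tm3}~(1). Part~(2) is Theorem~\ref{tm:small} applied to the set of rational preperiodic points. \qed

\subsection{Proof of Theorem~\ref{tm2}.}

We use the following consequence of~\cite[Theorem~1.5]{JX}. Let $V\subsetneq\cM_d$ be an irreducible subvariety in which postcritically finite maps are Zariski dense. Mark the critical points of the map over the geometric generic point of $V$. Then the orbit of $(c_1,\ldots,c_N)$ under the product map is not Zariski dense in $(\p^1)^N$.

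It suffices to show that, for $m_d$ large, no map as in Theorem~\ref{tm2} lies in $Z_d$. Otherwise there is a sequence $[f_k]\in Z_d$ such that the critical points of $f_k$ land on cycles of pairwise coprime periods, all at least $k$. The Zariski closures of the tails of this sequence stabilize. Let $V$ be an irreducible component of the limit. Every dense Zariski open subset of $V$ contains $[f_k]$ for infinitely many $k$.

By~\cite{JX}, the generic orbit of $(c_1,\ldots,c_N)$ lies on a hypersurface, say of degree at most $e$ in each variable. We spread this hypersurface out over a finite cover of a dense open subset of $V$. For infinitely many $k$, the orbit of the $N$-tuple of critical points of $f_k$, suitably ordered, then lies on a hypersurface of degree at most $e$ in each variable.

By the Chinese remainder theorem, this orbit contains the product of the $N$ cycles on which the critical points land. A non-zero polynomial of degree at most $e$ in each variable cannot vanish on a product of sets that all have more than $e$ elements. This is a contradiction as soon as $k>e$. \qed

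\end{document}
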